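\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\GTOP}{G/\mathrm{TOP}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Topological mapping class groups of real projective spaces}
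\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the homeomorphism group of $\RP^4$ is disconnected.
More generally, every closed manifold homotopy equivalent to $\RP^n$, $n\ge 4$, has a homeomorphism which is pseudoisotopic but not isotopic to the identity.
Thus the Perron--Quinn theorem does not extend to closed 4-manifolds with fundamental group of order two.
The main step is to show that, on a homotopy projective space, the second Hatcher--Wagoner obstruction of a pseudoisotopy depends only on the homeomorphism at its end.
For $n\ge 7$, we deduce that the topological mapping class group of $\RP^n$ is abelian, and we determine its order.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Perron and Quinn states that pseudoisotopic homeomorphisms of a closed simply connected 4-manifold are isotopic \cite{Per86,Qui86,GGH26}.
In this paper we consider the smallest non-simply connected closed 4-manifold, the real projective space~$\RP^4$.
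All of its homeomorphisms are pseudoisotopic to the identity, so the Perron--Quinn theorem extends to $\RP^4$ if and only if $\Homeo(\RP^4)$ is connected.
As the isometry group $\SO(5)$ is connected, this is also the $\pi_0$ part of the topological generalized Smale conjecture for~$\RP^4$, the only spherical space form of dimension four other than the sphere.
On $S^4$, $\RP^2$ and $\RP^3$, every homeomorphism is isotopic to an isometry; see \cite{Qui86} for $S^4$ and \cite[Proposition~4.5]{BBC26} for~$\RP^3$.

We show that $\Homeo(\RP^4)$ is disconnected.
We also answer the corresponding question in all higher dimensions.
The homeomorphisms of $\RP^n$ have been classified up to pseudoisotopy; see Jahren and Kwasik \cite[Theorem~5.1]{JK11}.
By Hatcher and Wagoner~\cite{HW73}, a high-dimensional $\RP^n$ has exactly one nontrivial isotopy class of pseudoisotopies.
To our knowledge, it was not known whether this class ends at a nontrivial mapping class.
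We prove that it does.

Homeomorphisms that are pseudoisotopic but not isotopic to the identity have been found on a number of 4-manifolds.
Budney and Gabai treated $S^1\times D^3$ and hyperbolic 4-manifolds~\cite{BG25}, and Lin, Xie and Zhang treated $Y\times I$ for oriented 3-manifolds $Y$ with infinite fundamental group~\cite{LXZ26}.
The work closest to ours is that of Galvin and Nonino~\cite{GN25}, which follows work of Kwasik~\cite{Kwa87} and Singh~\cite{Sin21}.
They realized the Hatcher--Wagoner obstructions by topological pseudoisotopies of 4-manifolds with good fundamental group, and obtained nontrivial mapping classes on many products $Y\times S^1$.
All earlier closed 4-dimensional examples that we know of have infinite fundamental group.

The Hatcher--Wagoner obstructions are invariants of pseudoisotopies.
To obtain an invariant of homeomorphisms, one has to control their values on \emph{inertial} pseudoisotopies, those which end at the identity.
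The usual tool is a duality formula, and it is effective when some element of the fundamental group is not conjugate to its inverse.
This is a hypothesis of \cite[Theorem~1.5]{GN25}.
For $\RP^n$ the duality formula gives no information.
We use covering spaces instead.

\subsection{Main results}

Manifolds are compact, connected and topological unless we say otherwise.
We write $C_k$ for the cyclic group of order~$k$ when it occurs as a fundamental group.
A \emph{homotopy projective space} is a closed manifold homotopy equivalent to~$\RP^n$.
Equivalently, it is the quotient of $S^n$ by a free involution.

A \emph{pseudoisotopy} of a closed manifold $M$ is a homeomorphism $F$ of $M\times I$ which fixes $M\times 0$ pointwise.
Its restriction to $M\times 1$ is a homeomorphism of~$M$, which we call the \emph{top} of~$F$.
Let
\[
  K(M)\subset\pi_0\Homeo(M)
\]
be the subgroup of mapping classes that are tops of pseudoisotopies.

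\subsubsection{The invariant}

If $M$ is a homotopy projective space of dimension at least four, then a pseudoisotopy $F$ of $M$ has a second Hatcher--Wagoner obstruction $\Theta(F)\in\Z_2$.
It vanishes if and only if $F$ becomes trivial after taking the product with a cube.
We review this in Section~\ref{sec:review}.

\begin{theoremalpha}\label{thm:invariant}
Let $M$ be a homotopy projective space of dimension $n\ge 4$.
Then $\Theta$ vanishes on every inertial pseudoisotopy of~$M$.
Consequently, there is a well-defined homomorphism
\[
  \theta\colon K(M)\to\Z_2
\]
which sends the top of $F$ to~$\Theta(F)$.
\end{theoremalpha}

The proof is as follows.
The projective space $\RP^4$ does not properly cover any manifold, but after suspending the involution several times we reach a projective space which double covers a lens space with fundamental group~$C_4$.
Pseudoisotopies can be suspended too, without losing~$\Theta$.
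Surgery theory shows that, up to modifications that do not change $\Theta$, every inertial pseudoisotopy of the suspension is lifted from the lens space.
Finally, $\Theta$ vanishes on such a lift, because each contribution to it occurs twice.

\subsubsection{Realization}

Combining Theorem~\ref{thm:invariant} with the realization theorem of~\cite{GN25}, we obtain the following.

\begin{theoremalpha}\label{thm:realization}
For every homotopy projective space $M$ of dimension $n\ge 4$, the homomorphism $\theta$ is onto.
In particular, $M$ has a homeomorphism which is pseudoisotopic but not isotopic to the identity.
It can be chosen to be supported in a tubular neighborhood of a circle.
If $n\ge 7$, then $\theta$ is an isomorphism.
\end{theoremalpha}

\subsubsection{Dimension four}

There are two homotopy projective spaces of dimension four, namely $\RP^4$ and the non-smoothable manifold~$*\RP^4$; see~\cite{HKT94}.

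\begin{theoremalpha}\label{thm:four}
Let $M$ be $\RP^4$ or~$*\RP^4$.
Then $K(M)=\pi_0\Homeo(M)$, and $\theta$ is an epimorphism
\[
  \pi_0\Homeo(M)\to\Z_2.
\]
In particular, $\RP^4$ has a homeomorphism which is not isotopic to any isometry.
\end{theoremalpha}

A self-map of a standard sphere is \emph{odd} if it commutes with the antipodal map.

\begin{corollaryalpha}\label{cor:applications}
\leavevmode
\begin{enumerate}
\item There is an odd homeomorphism of $S^4$ which is isotopic to the identity, and homotopic to the identity through odd maps, but is not isotopic through odd homeomorphisms to any orthogonal map.
\item There is a nontrivial $\RP^4$-bundle over $S^1$ whose total space is homeomorphic to $\RP^4\times S^1$.
\end{enumerate}
\end{corollaryalpha}

\subsubsection{High dimensions}

\begin{theoremalpha}\label{thm:high}
Let $n\ge 7$ and $m=\lfloor (n+2)/4\rfloor$.
Then $\pi_0\Homeo(\RP^n)$ is an abelian group, of order $2^m$ if $n$ is even and of order $2^{m+1}$ if $n$ is odd.
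Its quotient by $K(\RP^n)\cong\Z_2$ is elementary abelian.
\end{theoremalpha}

We do not determine whether the extension in Theorem~\ref{thm:high} splits.
In dimension four, our results leave two further questions open:
\emph{is $\theta\colon\pi_0\Homeo(\RP^4)\to\Z_2$ injective, and is it nonzero on some diffeomorphism?}

\subsection{Organization of the paper}

Section~\ref{sec:review} collects the results from pseudoisotopy theory and surgery theory that we use.
In Section~\ref{sec:operations}, we study $\Theta$ under double covers and suspensions.
In Section~\ref{sec:inertial}, we analyze inertial pseudoisotopies and prove Theorem~\ref{thm:invariant}.
The remaining results are proved in Section~\ref{sec:structure}.

\section{Pseudoisotopies and surgery}\label{sec:review}

Nothing in this section is new.
We state the known results only in the generality that we need.

\subsection{The Hatcher--Wagoner theorem}

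For a manifold $M$, possibly with boundary, let $P(M)$ be the group of homeomorphisms of $M\times I$ that fix $M\times 0$ pointwise.
Let $P_\partial(M)$ be the subgroup that also fixes $\partial M\times I$.
By uniqueness of collars, $\pi_0P_\partial(M)\cong\pi_0P(M)$.
We call $F\in P(M)$ \emph{trivial} if it lies in the identity path component.
Level-preserving pseudoisotopies are trivial.

The maps $F\mapsto F\times\id$ define the stable group
\[
  \cP(M)=\operatorname*{colim}_{k}\,\pi_0P(M\times I^k).
\]
A codimension zero embedding $M\subset M'$ induces a homomorphism $\cP(M)\to\cP(M')$, by extending elements of $P_\partial$ by the identity.
See \cite{Hat78} for these constructions.

\begin{theorem}[Hatcher--Wagoner]\label{thm:HW}
Let $M$ be a manifold with $\pi_2(M)=0$ whose fundamental group $\pi$ is $\Z$, $C_2$ or~$C_4$.
\begin{enumerate}
\item There is an isomorphism $\Theta\colon\cP(M)\to\Z_2[\pi]/\Z_2\cdot 1$, which is natural for codimension zero embeddings between such manifolds.
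\item If $\dim M\ge 7$, then $\pi_0P(M)\to\cP(M)$ is an isomorphism.
If in addition $M$ is smooth, then every class is represented by a smooth pseudoisotopy admitting a Cerf graphic which consists of a single eye.
\end{enumerate}
\end{theorem}

This is proved in \cite{HW73} for smooth pseudoisotopies, and is carried over to the topological category in \cite{BL74,BLR75,Ped77}.
Igusa's correction \cite{Igu84} concerns the first Postnikov invariant, which is zero here.
The first obstruction group $\Wh_2(\pi)$ does not appear because it vanishes for the three groups in question.
For $\Z$ this follows from the fundamental theorem of algebraic $K$-theory.
For $C_2$ and $C_4$, see \cite{Dun75,Ste80}.

We write $\Theta(F)$ for the value of $\Theta$ on the stable class of~$F$.
When $\pi=C_2$, the target is~$\Z_2$.

We will use the geometric formula for~$\Theta$; see \cite[Part~I, Chapter~VII]{HW73} or \cite[Section~2.2]{GN25}.
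Suppose that a smooth pseudoisotopy $F$ is described by a one-parameter family of handle decompositions whose graphic consists of nested eyes, with independent births and deaths and no handle slides.
Let $A_i$ and $B_i$ be the traces, in the middle level, of the attaching sphere and the belt sphere belonging to the $i$th eye.
Then $A_i\cap B_i$ consists of an arc and some circles.
Each circle $c$ determines an element $g_c\in\pi$, by going from the arc to $c$ in $A_i$ and returning in~$B_i$.
It also determines an element $\epsilon_c\in\Z_2$, by comparing the two framings that $c$ receives from $A_i$ and~$B_i$.
Then
\begin{equation}\label{eq:theta}
  \Theta(F)=\sum_i\ \sum_{c\subset A_i\cap B_i}\epsilon_c\, g_c .
\end{equation}
The intersections $A_i\cap B_j$ with $i\ne j$ do not contribute.

An inertial pseudoisotopy of a closed manifold $X$ is the same thing as a homeomorphism of $X\times I$ that fixes the boundary.
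So it makes sense for two of them to be pseudoisotopic rel boundary.

\begin{lemma}\label{lem:duality}
Let $X$ be a homotopy projective space of dimension at least~$7$.
If an inertial pseudoisotopy $G$ of $X$ is pseudoisotopic to the identity rel boundary, then $\Theta(G)=0$.
\end{lemma}

\begin{proof}
By hypothesis, the class of $G$ lies in the image of the map $\pi_0P_\partial(X\times I)\to\pi_0P(X)$ which takes a pseudoisotopy of $X\times I$ to its top.
The stabilization $\pi_0P(X)\to\pi_0P_\partial(X\times I)$ is onto by Theorem~\ref{thm:HW}.
The composite of the two maps is $x\mapsto x+\bar x$, where the bar is the involution that turns a pseudoisotopy upside down \cite[Section~2]{Hat78}.
Since $\pi_0P(X)\cong\Z_2$, we have $\bar x=x$, and the composite is zero.
\end{proof}

\subsection{Results in dimension four}

We need two 4-dimensional inputs.
The first is that
\begin{equation}\label{eq:sphere}
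  \pi_0P(S^n)=0\qquad\text{for } n\ge 4.
\end{equation}
For $n=4$ this is a case of the Perron--Quinn theorem \cite{Per86,Qui86,GGH26}, and for $n\ge5$ it is a case of the topological version of Cerf's theorem \cite{Cer70,Ped77}.
The second is the following.

\begin{theorem}[Galvin--Nonino]\label{thm:GN}
If $V$ is a $D^3$-bundle over $S^1$, then $\pi_0P_\partial(V)\to\cP(V)$ is onto.
\end{theorem}

Indeed, \cite[Theorem~1.2]{GN25} states that, on a compact topological 4-manifold with good fundamental group, every value of the second obstruction is realized by a pseudoisotopy with vanishing first obstruction.
The obstructions there are defined as the Hatcher--Wagoner obstructions of a stabilization.
The group $\pi_1(V)=\Z$ is good.

\subsection{Surgery on projective spaces and lens spaces}

By a \emph{homotopy lens space} we always mean a closed manifold homotopy equivalent to $S^N/C_4$, where $N$ is odd and $C_4$ acts by complex scalars.
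Its double cover is a homotopy projective space.

Let $Y$ be a homotopy projective space or a homotopy lens space, with fundamental group~$\pi$.
Let $k\le 2$, and suppose that $d=\dim Y+k\ge 5$.
We write $\cS(Y\times D^k)$ for the topological structure set rel boundary, and $\cN(Y\times D^k)=[S^k\wedge Y_+,\GTOP]$ for the set of normal invariants.
They fit into the surgery exact sequence \cite{Wal99,KS77}
\[
  \cN(Y\times D^{k+1})\to L_{d+1}(\pi)\to\cS(Y\times D^k)\to\cN(Y\times D^k)\to L_d(\pi).
\]
Decorations play no role, since $\Wh(C_2)=\Wh(C_4)=0$.
We use the following facts.

\begin{itemize}
\item[(S1)] For $i=0,1,2,3$, the group $L_i(C_2)$ is $\Z^2,0,\Z_2,\Z_2$ in the orientable case and $\Z_2,0,\Z_2,0$ in the nonorientable case \cite[Theorem~13A.1]{Wal99}.
In both cases $L_2(C_2)$ is the image of $L_2(1)$, so it acts trivially on topological structure sets.

\item[(S2)] In the orientable case, $L_1(C_4)=0$; see~\cite{HT00}.

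\item[(S3)] The group $\cN(Y\times D^k)$ is finitely generated and has no odd torsion, by the Atiyah--Hirzebruch spectral sequence.
Since $\GTOP$ is 2-locally a product of Eilenberg--MacLane spaces \cite{MM79}, there is a bijection
\[
  \cN(Y\times D^k)_{(2)}\cong\prod_{i\ge1}H^{4i-k}(Y;\Z_{(2)})\times H^{4i-2-k}(Y;\Z_2).
\]
It is natural in $Y$, and it is additive when $k\ge1$.
\end{itemize}

A homotopy $h_s$ between two homeomorphisms of $Y$ defines an element of $\cS(Y\times I)$, represented by the map $(y,s)\mapsto(h_s(y),s)$.
We call its normal invariant the \emph{normal invariant of the homotopy}.
It is additive under concatenation.
The element of $\cS(Y\times I)$ is trivial if and only if the map is homotopic rel boundary to a homeomorphism.

\begin{lemma}\label{lem:exponent}
The image of $\cS(Y\times I)$ in $\cN(Y\times I)$ is contained in the torsion subgroup, which is $\bigoplus_{i\ge0}H^{4i+1}(Y;\Z_2)$.
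\end{lemma}

\begin{proof}
The group $H^{4i-1}(Y;\Z_{(2)})$ vanishes unless $4i-1=\dim Y$.
In that case $\cN(Y\times I)$ has rank one, and the signature obstruction is a nonzero homomorphism to~$\Z$.
Its kernel is the torsion subgroup, and it vanishes on $\cS(Y\times I)$.
The description of the torsion subgroup follows from~(S3).
\end{proof}

\section{Double covers and suspensions}\label{sec:operations}

A pseudoisotopy of a manifold has a unique lift to a pseudoisotopy of any given finite cover, namely the lift which is the identity at level~$0$.
We always use this lift.

\subsection{Pseudoisotopies lifted from a lens space}

\begin{proposition}\label{prop:transfer}
Let $L$ be a homotopy lens space of dimension $N\ge 7$, and let $X$ be its double cover.
Then the lift to $X$ of any pseudoisotopy of $L$ is trivial.
\end{proposition}

\begin{proof}
Let $V\cong S^1\times D^{N-1}$ be a tubular neighborhood of a circle generating~$\pi_1(L)$.
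Since $\Z\to C_4$ is onto, so is $\pi_0P_\partial(V)\to\pi_0P(L)$, by Theorem~\ref{thm:HW}.
The preimage of $V$ in $X$ is the connected double cover~$\widehat V$.
So it suffices to show that the lift $\widehat F\in P_\partial(\widehat V)$ of any $F\in P_\partial(V)$ has $\Theta(\widehat F)=0$.

By Theorem~\ref{thm:HW}, we may assume that $F$ is smooth and is described by a family of functions and gradient-like vector fields with a single eye.
Lift this family to~$\widehat V\times I$.
The lifted family has two eyes, interchanged by the deck transformation.
No trajectory joins two critical points of the same index, two birth points, or two death points, since it would project to a nonconstant trajectory from a critical point to itself.
Thus there are no handle slides, and the births and deaths are independent.
A small adjustment of the critical values and of the birth and death times makes the eyes nested, without affecting the circles of intersection.

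We can therefore apply~\eqref{eq:theta}.
The deck transformation carries $(A_1,B_1)$ to $(A_2,B_2)$, so it matches the circles of $A_1\cap B_1$ with those of $A_2\cap B_2$.
It preserves $\epsilon_c$ because it is a diffeomorphism, and it preserves $g_c$ because it acts trivially on~$\pi_1(\widehat V)$.
Every term of \eqref{eq:theta} thus occurs twice, and $\Theta(\widehat F)=0$.
\end{proof}

\subsection{Suspension of pseudoisotopies}

Let $M=\Sigma/T$ be a homotopy projective space of dimension $n\ge4$, where $T$ is a free involution of $\Sigma\cong S^n$.
The join of $T$ with the antipodal map is a free involution of $\Sigma*S^{k-1}\cong S^{n+k}$.
Its quotient $M^{(k)}$ is the classical $k$-fold \emph{suspension} of~$M$; see \cite{LdM71} and \cite[Chapter~14]{Wal99}.
We have $(M^{(k)})^{(l)}=M^{(k+l)}$ and $(\RP^n)^{(k)}=\RP^{n+k}$.

\begin{proposition}\label{prop:suspension}
Let $F\in P(M)$, and let $\tilde f\colon\Sigma\to\Sigma$ be the top of its lift.
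For each $k\ge1$ there is $F^{(k)}\in P(M^{(k)})$ with the following properties.
\begin{enumerate}
\item The top of the lift of $F^{(k)}$ to $\Sigma*S^{k-1}$ is $\tilde f*\id$.
\item If $\Theta(F)\neq0$, then $\Theta(F^{(k)})\ne0$.
\end{enumerate}
\end{proposition}

The proof uses a standard fact about disk bundles.
Let $\xi$ be a Euclidean vector bundle over a manifold $Y$, and let $F\in P(Y)$.
Since $Y\times I$ deformation retracts to $Y\times0$, there is an orthogonal automorphism of $\xi\times I$ which covers $F$ and is the identity over $Y\times 0$.
It is unique up to homotopy through such automorphisms.
Restricting it to the disk bundle, we obtain $F^\xi\in P(D(\xi))$.

\begin{lemma}\label{lem:disk-bundle}
If $F^\xi$ is zero in $\cP(D(\xi))$, then $F$ is zero in~$\cP(Y)$.
\end{lemma}

\begin{proof}
The construction takes trivial pseudoisotopies to trivial ones, by the covering homotopy theorem.
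By uniqueness, it is stabilization when the bundle is trivial, and iterating it corresponds to taking Whitney sums.
Suppose that $F^{\xi\oplus\R^j}$ is trivial, and choose $\xi'$ such that $\xi\oplus\xi'$ is a trivial bundle.
Then $F^{\xi\oplus\R^j\oplus\xi'}$ is trivial, and it is a stabilization of~$F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:suspension}]
By induction, it suffices to treat $k=1$.
Let $D=\{rx\mid x\in\Sigma,\ 0\le r\le1\}$ be the cone on~$\Sigma$, which is a ball.
Then $M^{(1)}$ is obtained from $D$ by identifying $x$ with $Tx$ for $x\in\Sigma=\partial D$.

Let $\widetilde F\in P(\Sigma)$ be the lift of~$F$.
Define a homeomorphism of $\partial(D\times I)$ to be the identity on $D\times0$, the map $\widetilde F$ on $\Sigma\times I$, and the cone on $\tilde f$ on $D\times1$.
Extend it over the ball $D\times I$ by coning.
Since $\widetilde F$ commutes with $T$, the result descends to a pseudoisotopy $F^{(1)}$ of~$M^{(1)}$.
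It satisfies~(1).

To prove (2), we first move the support of $F^{(1)}$ near~$M$.
By \eqref{eq:sphere}, there is a path $\widetilde F_r$ in $P(\Sigma)$, for $\frac12\le r\le 1$, from the identity to~$\widetilde F$.
We do not require $\widetilde F_r$ to be equivariant for $r<1$.
Define a homeomorphism $F'$ of $D\times I$ by
\[
  F'(rx,s)=(ry,s'),\qquad\text{where } (y,s')=\widetilde F_r(x,s),
\]
for $r\ge\frac12$, and by the identity for $r\le\frac12$.
It agrees with the previous homeomorphism on $D\times0\cup\Sigma\times I$, which is a hemisphere of $\partial(D\times I)$.
By the Alexander trick, the two are isotopic relative to this hemisphere.
The isotopy descends to $M^{(1)}\times I$, so $F'$ and $F^{(1)}$ define the same element of $\pi_0P(M^{(1)})$.

Let $U\subset M^{(1)}$ be the image of $\{r\ge\frac12\}$.
It is the disk bundle of the line bundle $\lambda$ over $M$ associated with the cover $\Sigma\to M$.
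The pseudoisotopy $F'$ is the extension by the identity of an element $F'|_U\in P_\partial(U)$.
Replacing $\widetilde F_r$ by $\widetilde F_{r+u(1-r)}$, for $0\le u\le1$, gives a path in $P(U)$ from $F'|_U$ to~$F^\lambda$.
So if $\Theta(F)\ne0$, then $F'|_U$ is nonzero in $\cP(U)$ by Lemma~\ref{lem:disk-bundle}.
The inclusion $U\subset M^{(1)}$ induces an isomorphism on~$\pi_1$, and hence on $\cP$ by Theorem~\ref{thm:HW}.
It follows that $\Theta(F^{(1)})\neq0$.
\end{proof}

\section{Inertial pseudoisotopies}\label{sec:inertial}

An inertial pseudoisotopy $G$ of a closed manifold $Y$ determines a loop of self-maps of~$Y$, based at the identity, by projecting $G(\,\cdot\,,s)$ to~$Y$.
We call it the \emph{loop of~$G$}.
Any loop of self-maps based at the identity lifts to a path of self-maps of the universal cover, from the identity to a deck transformation.
We call this deck transformation the \emph{holonomy}.
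Both the homotopy class of the loop and its holonomy are multiplicative under composition of inertial pseudoisotopies.
Two inertial pseudoisotopies are homotopic rel boundary if and only if their loops are homotopic.

\subsection{Loops of equivariant maps}

Let $X=\Sigma/T$ be a homotopy projective space of dimension $N\ge4$, with covering map $p\colon\Sigma\to X$.
Let $\cO$ be the space of self-maps of $\Sigma$ that commute with~$T$, based at the identity.
Loops of self-maps of $X$ with trivial holonomy are the same as loops in~$\cO$.
The two lemmas in this subsection are essentially known; compare \cite{BS74} and \cite[Section~5]{JK11}.
We give direct proofs.

The space $\cO$ is the space of sections of the sphere bundle $\Sigma\times_T\Sigma\to X$.
The sections that agree with the identity outside a ball in $X$ form a copy of $\Omega^NS^N$.
Let $e\in\pi_1(\cO)$ be the image of the generator $\eta$ of $\pi_1(\Omega^NS^N)=\pi_{N+1}(S^N)\cong\Z_2$.

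\begin{lemma}\label{lem:loops}
If $\rho\in\pi_1(\cO)$ has nonzero image in $\pi_1(\Map(\Sigma,\Sigma),\id)$, then $\pi_1(\cO)=\{1,e,\rho,\rho e\}$.
\end{lemma}

\begin{proof}
Let $X^\circ$ be the complement of the open ball.
Restricting sections to $X^\circ$ is a fibration with fiber $\Omega^NS^N$.
The cohomology of $X^\circ$ vanishes in degrees $\ge N$, for all coefficients, and $T$ acts on $\pi_N(\Sigma)$ by the orientation character $w$ of~$X$.
By obstruction theory and duality, the fundamental group of the space of sections over $X^\circ$ is
\[
  H^{N-1}(X^\circ;\Z^w)\cong H_1(X^\circ,\partial X^\circ;\Z)\cong\Z_2.
\]
So the subgroup $\{1,e\}$ has index at most two in~$\pi_1(\cO)$.
As a loop of self-maps of $\Sigma$, the class $e$ is supported in two disjoint balls, each of which contributes~$\eta$.
Hence $e$ is trivial in $\pi_1(\Map(\Sigma,\Sigma),\id)\cong\Z_2$, and $\rho\notin\{1,e\}$.
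\end{proof}

\begin{lemma}\label{lem:arf}
The normal invariant of $e$ in $\cN(X\times I)$ is nonzero.
In particular, $e$ is not the loop of an inertial pseudoisotopy.
\end{lemma}

\begin{proof}
Let $W=X\times I$, and let $h\colon W\to W$ be the homotopy equivalence defined by~$e$.
Up to homotopy rel boundary, $h$ is a pinch map.
That is, there are balls $B_0\subset B$ in the interior of $W$ such that $h$ is the identity outside $B$, maps $B\smallsetminus B_0$ into $B$, and is given on $B_0$ by
\[
  B_0/\partial B_0\xrightarrow{\ \eta\ }\Sigma\xrightarrow{\ p\ }X\times\tfrac12.
\]
Choose a locally flat circle $c\subset X$ generating $\pi_1(X)$ such that the annulus $A=c\times I$ is disjoint from~$B$.
Let $\tilde c=p^{-1}(c)$.
Write $\Sigma=\R^N\cup\{\infty\}$, where $\infty\notin\tilde c$ is the base point.
We take $\eta$ to be the Pontryagin--Thom collapse of a tube $S^1\times\R^N\subset B_0$ around a circle with the Lie framing.
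Then $h$ is transverse to $A$, and
\[
  h^{-1}(A)=A\sqcup Q,\qquad Q=S^1\times\tilde c.
\]

Since $\Sigma$ is stably parallelizable, the identity of the tangent bundle $\tau_W$ outside $B$ extends to a stable isomorphism $b\colon\tau_W\to h^*\tau_W$.
The pair $(h,b)$ represents the normal invariant of~$h$.
It restricts to a normal map $A\sqcup Q\to A$ which is the identity on~$A$.
It suffices to show that this normal map has Kervaire invariant one.

The covering $\tilde c\to c$ has even degree, so $H_1(Q;\Z_2)\to H_1(A;\Z_2)$ is zero.
Thus, after $Q$ is joined to $A$ by a tube, the mod~2 surgery kernel is $H_1(Q;\Z_2)$.
The quadratic form on the kernel is that of the stable framing of $Q$ pulled back from any framing of~$A$.
We use the framing of $A$ given by the Lie framing of~$c$.

As $B_0$ is contractible, the restriction of $b$ to $B_0$ agrees, up to homotopy and a reflection, with the isomorphism determined by stable framings of $B_0$ and~$\Sigma$.
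On $S^1\times\R^N$, that isomorphism is the product of the Lie framing of $S^1$ with the identity of~$\tau_{\R^N}$.
The Lie framing of $c$ lifts to the Lie framing of~$\tilde c$.
So the torus $Q$ receives the product of two Lie framings, and its Arf invariant is one.
\end{proof}

\subsection{Descending to a lens space}

The next lemma is in the spirit of the classification of homotopy projective spaces and lens spaces in \cite[Chapter~14]{Wal99}.

\begin{lemma}\label{lem:descent}
Let $L$ be a homotopy lens space of dimension $N\ge5$, with double cover~$X$.
Let $k\in\{0,2\}$, and suppose that $N+k\equiv1\pmod4$.
Then the map $\cS(L\times D^k)\to\cS(X\times D^k)$ given by taking double covers is onto.
\end{lemma}

\begin{proof}
The map $\cS(X\times D^k)\to\cN(X\times D^k)$ is injective, since $L_{N+k+1}(C_2)=L_2(C_2)$ acts trivially by~(S1).
The map $\cS(L\times D^k)\to\cN(L\times D^k)$ is onto, since $L_{N+k}(C_4)=0$ by~(S2).
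So it suffices to show that the pullback $\cN(L\times D^k)\to\cN(X\times D^k)$ is onto.

By (S3), both groups are finite 2-groups, and they are products of cohomology groups in even degrees.
The generator $u$ of $H^2(X;\Z)$ is pulled back from~$L$, because a faithful character of $C_4$ restricts to the nontrivial character of~$C_2$.
For each $j$, the groups $H^{2j}(X;\Z_{(2)})$ and $H^{2j}(X;\Z_2)$ are generated by the image of~$u^j$.
Hence the pullback is onto in each even degree.
\end{proof}

\begin{lemma}\label{lem:null}
Let $X=\Sigma/T$ be the double cover of a homotopy lens space $L$ of dimension $N\ge7$, where $N\equiv3\pmod4$.
\begin{enumerate}
\item If the loop of an inertial pseudoisotopy $G$ of $X$ is null-homotopic, then $\Theta(G)=0$.
\item There is an inertial pseudoisotopy $G_T$ of $X$ with holonomy $T$ and $\Theta(G_T)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A homotopy rel boundary from the identity to $G$ gives a self-homotopy equivalence $H$ of $(X\times I)\times I$ which is $G$ on the face $(X\times I)\times1$ and the identity on the rest of the boundary.
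It represents an element of $\cS(X\times D^2)$.
By Lemma~\ref{lem:descent}, this element is the double cover of a structure $H'\colon W'\to(L\times I)\times I$.
By the $s$-cobordism theorem, we can identify $W'$ with $(L\times I)\times I$ so that $H'$ is the identity on the boundary away from $(L\times I)\times1$.
On that face, $H'$ is an inertial pseudoisotopy $G'$ of~$L$.

Let $\widehat H'$ and $\widehat G'$ be the lifts to the double covers.
Since $H$ and $\widehat H'$ represent the same structure, there is a homeomorphism $\Phi$ of $(X\times I)\times I$ such that $\widehat H'\Phi$ is homotopic to $H$ rel boundary.
Then $\Phi$ is a pseudoisotopy rel boundary from the identity to $(\widehat G')^{-1}G$.
By Lemma~\ref{lem:duality} and Proposition~\ref{prop:transfer},
\[
  \Theta(G)=\Theta(\widehat G')=0.
\]

(2) Multiplication by $\exp(\pi is/2)$, for $0\le s\le 1$, is a loop of self-maps of $S^N/C_4$ whose holonomy generates~$C_4$.
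Transport it by a homotopy equivalence to a loop $\gamma$ of self-maps of~$L$.
By Lemma~\ref{lem:exponent}, the normal invariant of $\gamma^2$ is zero.
The map $\cS(L\times I)\to\cN(L\times I)$ is injective, since $L_{N+2}(C_4)=0$ by~(S2).
So $\gamma^2$ is homotopic to the loop of an inertial pseudoisotopy of~$L$.
Its holonomy is the element $T$ of order two in~$C_4$.
Its lift $G_T$ to $X$ is therefore inertial, with holonomy~$T$.
By Proposition~\ref{prop:transfer}, $\Theta(G_T)=0$.
\end{proof}

\subsection{Vanishing of the obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
Write $M=\Sigma/T$, and suppose that $F$ is an inertial pseudoisotopy of $M$ with $\Theta(F)\neq0$.
Choose $k\ge2$ such that $N=n+k$ satisfies $N\ge7$ and $N\equiv3\pmod 4$.
Let $X=M^{(k)}$.

First we check that $X$ double covers a homotopy lens space.
Apply Lemma~\ref{lem:descent} to $S^{N-2}/C_4$ and~$D^0$.
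It shows that $M^{(k-2)}$ double covers a homotopy lens space.
So the involution of $\Sigma*S^{k-3}$ is the square of the generator of a free $C_4$-action.
Take the join with the action of $C_4$ on $S^1$ by scalars.
The quotient is a homotopy lens space with double cover~$X$.
Thus Lemma~\ref{lem:null} applies to~$X$.

Next we produce an inertial pseudoisotopy $G$ of $X$ with $\Theta(G)\ne0$.
By Proposition~\ref{prop:suspension}, we have $\Theta(F^{(k)})\ne0$, and the top of $F^{(k)}$ is induced by $\tilde f*\id$, where $\tilde f\in\{\id,T\}$ is the holonomy of~$F$.
If $\tilde f=\id$, take $G=F^{(k)}$.
If $\tilde f=T$, then the fixed point free map $T$ is homotopic to the identity, so $n$ is odd and $k$ is even.
The maps $T*\id$ and $\id*(-\id)$ induce the same homeomorphism of~$X$.
It is isotopic to the identity, since $-\id\in\SO(k)$.
Composing $F^{(k)}$ with a level-preserving pseudoisotopy, we obtain~$G$.

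By Lemma~\ref{lem:null}(2), we may compose $G$ with $G_T$ if necessary, and assume that $G$ has trivial holonomy.
Its loop then lies in~$\pi_1(\cO)$.
Let $\rho\in\pi_1(\cO)$ be the loop that rotates the last two coordinates of $S^{k-1}$ through a full turn.
A homeomorphism $\Sigma\cong S^n$ identifies $\rho$, nonequivariantly, with the generator of $\pi_1\SO(N+1)$.
This generator is nonzero in $\pi_1(\Map(S^N,S^N),\id)$.
By Lemma~\ref{lem:loops}, the loop of $G$ is one of $1$, $e$, $\rho$, $\rho e$.

The class $\rho$ is the loop of a level-preserving inertial pseudoisotopy, on which $\Theta$ vanishes.
So we may assume that the loop of $G$ is $1$ or~$e$.
Lemma~\ref{lem:arf} excludes~$e$.
Now Lemma~\ref{lem:null}(1) gives $\Theta(G)=0$, a contradiction.
This proves the first assertion.

If $F_0$ and $F_1$ have isotopic tops, then $F_1^{-1}F_0$ is the composite of an inertial pseudoisotopy and a level-preserving one.
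Hence $\Theta(F_0)=\Theta(F_1)$, and $\theta$ is well defined.
It is a homomorphism because $\Theta$ is.
\end{proof}

\section{Realization and the mapping class groups}\label{sec:structure}

\subsection{Realization}

\begin{proof}[Proof of Theorem~\ref{thm:realization}]
Take a tubular neighborhood of a locally flat circle generating~$\pi_1(M)$.
It has the form $V\times I^{n-4}$, where $V$ is a $D^3$-bundle over~$S^1$.
By Theorem~\ref{thm:GN}, there is a pseudoisotopy of $V$ whose obstruction is the class of a generator of~$\pi_1(V)$.
Stabilize it to an element of $P_\partial(V\times I^{n-4})$, and extend by the identity to obtain $F\in P(M)$.
By naturality, $\Theta(F)\ne0$.
The top $f$ of $F$ is supported in the tubular neighborhood, and $\theta(f)\neq0$.
By Theorem~\ref{thm:invariant}, $f$ is not isotopic to the identity.

If $n\ge7$, then $K(M)$ is a quotient of $\pi_0P(M)\cong\Z_2$, so $\theta$ is an isomorphism.
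\end{proof}

\subsection{Dimension four}

Recall that odd self-maps of $S^n$ are classified, up to homotopy through odd maps, by their degree.
Hence every self-homotopy equivalence of $\RP^n$ is homotopic to the identity when $n$ is even.
When $n$ is odd there is one other homotopy class, represented by a reflection.

\begin{proof}[Proof of Theorem~\ref{thm:four}]
By Theorem~\ref{thm:realization}, it remains to see that every homeomorphism $f$ of $M$ is the top of a pseudoisotopy.
For $\RP^4$ this is part of the classification in~\cite{JK11}, and the following argument covers both cases.

Choose a homotopy from the identity to~$f$.
By (S1) and Lemma~\ref{lem:exponent}, the set $\cS(M\times I)$ injects into $H^1(M;\Z_2)\cong\Z_2$.
By Lemma~\ref{lem:arf}, we can make the normal invariant of the homotopy zero, by preceding it with the loop $e$ if necessary.
The homotopy then defines the trivial structure, so it is homotopic rel boundary to a homeomorphism of $M\times I$.
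This homeomorphism is a pseudoisotopy with top~$f$.

The last assertion follows because the isometry group of $\RP^4$ is connected.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
Let $F$ be a pseudoisotopy of $\RP^4$ whose top $f$ has $\theta(f)\ne0$, and let $\tilde f$ be the top of its lift to~$S^4$.
Then $\tilde f$ is odd, and the lift of $F$ provides a homotopy from the identity to $\tilde f$ through odd maps.
By \eqref{eq:sphere}, $\tilde f$ is isotopic to the identity.
An isotopy through odd homeomorphisms from $\tilde f$ to an orthogonal map would descend to an isotopy from $f$ to an isometry, which does not exist.
This proves~(1).

For (2), take the mapping torus of~$f$.
It is a nontrivial bundle because $f$ is not isotopic to the identity, and $F$ induces a homeomorphism between its total space and $\RP^4\times S^1$.
\end{proof}

\subsection{High dimensions}

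The following is the classification up to pseudoisotopy; see \cite[Theorem~5.1]{JK11}.
We include the short derivation from the facts above.

\begin{lemma}\label{lem:block}
Let $n\ge5$ and $m=\lfloor(n+2)/4\rfloor$.
Then $\pi_0\Homeo(\RP^n)/K(\RP^n)$ is an elementary abelian $2$-group, of rank $m-1$ if $n$ is even and of rank $m$ if $n$ is odd.
\end{lemma}

\begin{proof}
We first show that $\cS(\RP^n\times I)\cong(\Z_2)^m$.
By (S1), the group $L_{n+2}(C_2)$ is zero if $n\equiv3\pmod 4$.
If $n\equiv j\pmod4$ with $j\in\{0,1,2\}$, it is~$\Z_2$.
In that case, consider the element of $\cN(\RP^n\times D^2)$ which corresponds under (S3) to $a^{n-j}$, where $a$ generates $H^1(\RP^n;\Z_2)$.
By the Kervaire invariant formulas \cite[Section~13B]{Wal99}, its surgery obstruction is $\langle a^j\cdot a^{n-j},[\RP^n]\rangle=1$.
So in all cases $\cS(\RP^n\times I)$ is the kernel of
\[
  \cN(\RP^n\times I)\to L_{n+1}(C_2).
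\]
Note that $m$ is the number of positive integers less than $n$ that are congruent to $1$ modulo~$4$.
If $n\not\equiv1\pmod4$, the target is torsion-free, so by Lemma~\ref{lem:exponent} the kernel is the torsion subgroup~$(\Z_2)^m$.
If $n\equiv1\pmod4$, the map is a homomorphism $(\Z_2)^{m+1}\to\Z_2$ which is nonzero on the top class.
Again the kernel is~$(\Z_2)^m$.

By the $s$-cobordism theorem, the group of pseudoisotopy classes of homeomorphisms homotopic to the identity is the quotient of $\cS(\RP^n\times I)$ by the structures of loops of self-maps.
Nontrivial holonomy occurs only when $n$ is odd, and then it is realized by the loop of isometries~$\exp(\pi is)$.
So by Lemma~\ref{lem:loops}, every loop is homotopic to the product of a loop of isometries with $1$ or~$e$.
By Lemma~\ref{lem:arf}, the quotient is $(\Z_2)^{m-1}$.

This completes the proof for even~$n$.
For odd $n$, a reflection has order two and represents the other homotopy class.
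It acts trivially on $\cS(\RP^n\times I)$ by conjugation, since it acts trivially on mod~2 cohomology.
So it generates an additional direct factor~$\Z_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
By Theorem~\ref{thm:realization} and Lemma~\ref{lem:block}, it only remains to prove that $\pi_0\Homeo(\RP^n)$ is abelian.
Take two homeomorphisms of $\RP^n$, and lift them to odd homeomorphisms $\alpha$ and $\beta$ of~$S^n$.
By Lemma~\ref{lem:block}, their commutator is the top of some $F\in P(\RP^n)$.
The top of the lift of $F$ is $\pm[\alpha,\beta]$.
The minus sign can occur only for odd $n$, by degree considerations, and then we remove it by composing $F$ with the loop~$\exp(\pi is)$.

Let $k=n+2$, and write $S^{n+k}=S^n*S^n*S^0$.
By Proposition~\ref{prop:suspension}, the top of $F^{(k)}$ is induced by the commutator of $\alpha*\id*\id$ and $\beta*\id*\id$.
An element of $\SO(2n+3)$ which exchanges the first two factors conjugates $\beta*\id*\id$ to $\id*\beta*\id$.
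As $\SO(2n+3)$ is connected, these two maps are isotopic through odd homeomorphisms.
The second commutes with $\alpha*\id*\id$.
Hence the top of $F^{(k)}$ is isotopic to the identity.

By Theorem~\ref{thm:invariant}, we have $\Theta(F^{(k)})=0$, and so $\Theta(F)=0$ by Proposition~\ref{prop:suspension}.
Since $n\ge7$, Theorem~\ref{thm:HW} shows that $F$ is trivial.
Therefore the commutator is isotopic to the identity.
\end{proof}

\end{document}
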